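\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{protocol}{Protocol}

\newcommand{\poly}{\mathsf{poly}}
\newcommand{\polylog}{\mathsf{polylog}}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\NTIME}{\mathsf{NTIME}}
\newcommand{\IPP}{\mathsf{IPP}}
\newcommand{\Commit}{\mathsf{Commit}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\eq}{\mathsf{eq}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}

\title{Succinct Arguments and Distribution-Free Arguments of Proximity\\ from Exponentially Hard One-Way Functions}
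\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
With the help of an untrusted prover, a verifier can check that an $n$-bit input is close to a language in $\NC$ at a cost of about $\sqrt n$, even when closeness is measured under an unknown distribution. This cost is believed to be optimal for statistically sound proofs. Going below it, like verifying $\NP$ statements with less communication than the witness, has relied on collision-resistant hashing, its multi-collision variant, or more structured assumptions. Whether one-way functions can replace these is a long-standing question.

We show that sufficiently hard one-way functions can. If there is an exponentially hard regular one-way function (for instance, an injective one), then for some constant $\beta<1$ every language in $\NTIME(T)$ has a public-coin argument with communication $\tilde O(T^\beta)$, and the satisfiability of a formula on $m$ variables has one with communication $m^\beta$, up to polylogarithmic factors. Collision resistance has no black-box construction from this assumption. For hardness exponents above $2/3$ regularity is not needed, and $\beta$ tends to $0$ as the hardness approaches that of exhaustive search.

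As an application, every language in logspace-uniform $\NC$ has a distribution-free argument of proximity with $\tau\cdot n^{o(1)}$ queries, $O(1/\eps)$ samples and communication $(n/\tau)^\beta\cdot n^{o(1)}+\tilde O(1/\eps)$, for any $\tau\le\sqrt n$. For constant $\eps$, the total cost is polynomially smaller than $\sqrt n$.
\end{abstract}

\tableofcontents

\section{Introduction}

A property tester \cite{GGR98} reads a few positions of a long input and decides whether the input belongs to a language or is far from it. In an interactive proof of proximity ($\IPP$) \cite{EKR04,RVW13}, the tester may also question a prover that it does not trust. This makes sublinear verification possible for a whole complexity class: each language in logspace-uniform $\NC$ has an $\IPP$ with about $\tau$ queries and $n/\tau$ bits of communication \cite{RVW13,RR20}. Aaronson, Gur, Rajgopal and Rothblum \cite{AGRR23} carried this trade-off over to the \emph{distribution-free} setting, where distance is measured under an unknown distribution from which the verifier can draw samples. Their protocol pays an additional $\tilde O(1/\eps)$ for proximity parameter $\eps$.

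With statistical soundness, little room is left. Kalai and Rothblum \cite{KR15} showed, under a cryptographic assumption, that the product of the query and communication complexities must be $\Omega(n)$ for some language in $\NC^1$. A similar limit holds for $\NP$. A public-coin proof with $c$ bits of communication yields an algorithm with running time $2^{O(c)}\poly(n)$ \cite{GH98}. So a proof for 3SAT on $m$ variables with $m^{0.99}$ bits would refute the exponential time hypothesis.

\subsection{Arguments and their Assumptions}

Both limits disappear for \emph{arguments}, whose soundness is required only against efficient provers. Kilian \cite{Kil92} obtained arguments for $\NP$ with polylogarithmic communication by having the prover commit to a PCP with a Merkle tree. The same method gives arguments of proximity \cite{RVW13}. It needs collision-resistant hash functions.

Many basic cryptographic tools, such as pseudorandom generators, signatures and zero-knowledge proofs, have been built from one-way functions alone. Collision resistance is an exception. Simon \cite{Sim98} ruled out black-box constructions of it from one-way permutations, and the separation persists for exponentially hard permutations \cite{AS16}. Succinct arguments have since been based on multi-collision resistance \cite{BKP18,KNY18}, which is also not known to follow from one-wayness. This leaves the following question (see \cite{AR23,AR24}).

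\begin{quote}
\emph{Does the hardness of inverting a function suffice for arguments that are shorter than any statistically sound proof?}
\end{quote}

We give a positive answer when the function is hard enough.

\subsection{Our Results}

We call a function on $\kappa$-bit inputs \emph{$\gamma$-hard} if an algorithm running in time $t$ inverts it with probability at most about $t\cdot2^{-\gamma\kappa}$. It is \emph{exponentially hard} if it is $\gamma$-hard for some constant $\gamma>0$, however small. It is \emph{regular} if all points of its image have about the same number of preimages, and this number need not be known. Permutations and injective functions are regular. Section~\ref{sec:owf} has the formal definitions.

\subsubsection{Succinct arguments for $\NP$}

\begin{theorem}[\textbf{Succinct arguments from one-wayness}]\label{thm:np}
Suppose that there is an exponentially hard regular one-way function. Then there is a constant $\beta<1$ for which the following hold.
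\begin{enumerate}
\item For $n\le T(n)\le\poly(n)$, every language in $\NTIME(T)$ has a public-coin argument with communication $\tilde O(T^\beta)$ and verifier time $\tilde O(n+T^\beta)$.
\item Every $\NP$ relation that is decidable in logspace-uniform $\NC$ has a public-coin argument with communication $m^\beta\cdot\polylog(n)$ and verifier time $(n+m^\beta)\cdot\polylog(n)$, where $m$ is the length of the witness.
\end{enumerate}
In both cases the honest prover, given a witness, runs in polynomial time.
\end{theorem}

The second item covers SAT, with $m$ the number of variables. For a $\gamma$-hard function, the proof gives $\beta=1-\Omega(\gamma/\log(2/\gamma))$.

\paragraph{Comparison to earlier arguments from one-way functions.}
Amit and Rothblum \cite{AR23,AR24} used arbitrary one-way functions to construct constant-round arguments for bounded-depth computations, bounded-space computations and batches of unique-witness statements. All of these tasks also have short statistically sound proofs, and none is known to capture $\NP$. To our knowledge, Theorem~\ref{thm:np} gives the first classical argument for an $\NP$-complete language whose communication is polynomially smaller than the witness and whose only assumption is the hardness of inversion.

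\subsubsection{Other levels of hardness}

With more hardness we can drop regularity and make $\beta$ small. With less hardness we still save a super-polylogarithmic factor.

\begin{theorem}[\textbf{Succinctness versus hardness}]\label{thm:range}
The two items of Theorem~\ref{thm:np} also hold in each of the following cases.
\begin{enumerate}
\item There is a $\gamma$-hard function, not necessarily regular, with $\gamma>2/3$. Here $\beta<1$ is a constant, and $\beta=O\big(1/\log\frac1{1-\gamma}\big)$ as $\gamma\to1$.
\item There is a $1$-hard function, not necessarily regular. Here $\beta$ is any positive constant. Thus all of $\NP$ has arguments with communication $O(n^\delta)$, for every $\delta>0$.
\item There is a regular $2^{\kappa^c}$-secure function, for a rational $c\in(1/2,1)$. Here $\beta=1-(\log n)^{1-1/c-o(1)}$, so the communication for $\NTIME(T)$ is $T/2^{(\log n)^{2-1/c-o(1)}}$.
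\end{enumerate}
\end{theorem}

A random function is $1$-hard in our sense \cite{DGK17}.

\subsubsection{Distribution-free arguments of proximity}

We next return to verifiers that do not read their input.

\begin{theorem}[\textbf{Distribution-free arguments of proximity}]\label{thm:df}
Assume the hypothesis of Theorem~\ref{thm:np}, or one of the first two hypotheses of Theorem~\ref{thm:range}, and let $\beta$ be the corresponding constant. Let $\eps\ge1/\poly(n)$.
\begin{enumerate}
\item For every $1\le\tau\le\sqrt n$, every language in logspace-uniform $\NC$ has a distribution-free argument of proximity with $\tau\cdot n^{o(1)}$ queries, $O(1/\eps)$ samples and communication $(n/\tau)^\beta\cdot n^{o(1)}+\tilde O(1/\eps)$. The verifier runs in time $(\tau+(n/\tau)^\beta)\cdot n^{o(1)}+\tilde O(1/\eps)$.
\item For $n\le T(n)\le\poly(n)$, every language in $\NTIME(T)$ has a distribution-free argument of proximity with no queries, $O(1/\eps)$ samples, and communication and verifier time $\tilde O(T^\beta+1/\eps)$.
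\end{enumerate}
The honest prover runs in polynomial time, given a witness in the second item.
\end{theorem}

Setting $\tau=n^{\beta/(1+\beta)}$ makes the total cost for $\NC$ equal to $n^{\beta/(1+\beta)+o(1)}+\tilde O(1/\eps)$. The exponent is below $1/2$ for every $\beta<1$. This is new under our assumptions even for the uniform distribution. Table~\ref{tbl} compares the bounds.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|l|}
\hline
 & Assumption & Class & Queries & Communication\\\hline
\cite{AGRR23} & none & $\NC$ & $\tau+O(1/\eps)$ & $\tilde O(n/\tau+1/\eps)$\\\hline
Method of \cite{Kil92} & collision resistance & $\NP$ & none & $\tilde O(1/\eps)$\\\hline
Theorem~\ref{thm:df} & exp.\ hard, regular & $\NC$ & $\tau n^{o(1)}$ & $(n/\tau)^\beta n^{o(1)}+\tilde O(1/\eps)$\\\hline
Theorem~\ref{thm:df} & exp.\ hard, regular & $\NTIME(T)$ & none & $\tilde O(T^\beta+1/\eps)$\\\hline
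Theorem~\ref{thm:df} & $1$-hard & $\NP$ & none & $\tilde O(n^\delta+1/\eps)$\\\hline
\end{tabular}
\caption{Distribution-free verification. The second row assumes sub-exponential security.}
\label{tbl}
\end{table}

\paragraph{What remains open.}
We do not obtain succinct arguments from polynomially hard one-way functions, or from irregular functions with $\gamma\le2/3$. Our communication is a small power of the witness length rather than polylogarithmic, and the number of rounds is comparable to the communication. We do not know whether any of these limitations is necessary.

\subsection{Technical Overview}

\subsubsection{Proof outline of Theorems~\ref{thm:np} and~\ref{thm:range}}

As in Kilian's protocol, the main task is to commit to a long string with little communication, so that single positions can later be opened cheaply.

\paragraph{Compressing one block.}
Let $f$ be a one-way permutation on $\kappa$ bits, and view its input $x$ as $K$ symbols of $b=\kappa/K$ bits each. In \emph{interactive hashing} \cite{NOVY98}, the receiver sends hash functions $h_1,h_2,\dots$ one at a time, and the sender answers each with $h_j(f(x))$. A sender that keeps two inputs consistent with all of its answers can be steered, by rewinding, towards the preimage of a given challenge.

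Interactive hashing is normally used because it hides something about $x$. We use it because the answers are shorter than $x$. If $f$ is exponentially hard, the reduction can afford time $2^b$ per round, and can afford to leave a constant fraction of the challenge to chance. So there are constants $R<K$ such that $R$ rounds, with one symbol sent in each, bind the sender to $K$ symbols.

\paragraph{Composing in the right order.}
This compression cannot be placed in an ordinary Merkle tree. Its security requires the $j$th answer to be fixed \emph{before} the next hash function is revealed, and in a Merkle tree the intermediate values are never sent.

We therefore fix the answers by committing to them recursively. Cut a string of length $N$ into $N/K$ blocks, and run interactive hashing on all blocks with the same hash functions. In round $j$ the answers form a string of length $N/K$. The sender runs a complete commitment to this string, and only then receives $h_{j+1}$. The cost satisfies
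\[
C(N)=R\cdot C(N/K)+O(\text{key length}),
\]
so it is about $N^\beta$ with $\beta=\log R/\log K<1$. A position is opened by revealing its block and then opening one position in each of the $R$ shorter strings. The cost of an opening obeys the same recurrence.

\paragraph{Extraction without nested rewinding.}
The recursion has logarithmic depth, so an inductive security proof that loses a polynomial at each level would give nothing. We instead define a single extractor for the whole recursion tree. Whenever a recursive call ends, the extractor runs the \emph{original} cheating prover to completion many times, and records blocks that agree with the strings already extracted for the children of that call. If the prover later contradicts the extractor, consider a lowest node at which it does so. There, the extracted strings of the children serve as answers in one interactive hashing game, and the two conflicting blocks win that game. A union bound over the nodes completes the proof.

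\subsubsection{Proof outline of Theorem~\ref{thm:df}}

We want to replace the prover's $n/\tau$ bits in an $\IPP$ by commitments. The obstacle is that in \cite{RVW13,RR20,AGRR23} the \emph{verifier} also sends about $n/\tau$ random bits, to run many copies of the protocol of \cite{GKR15}. These bits cannot be compressed by a commitment.

We rearrange the protocol so that only the prover has long messages. The prover first sends a Reed--Solomon checksum, which is consistent with at most one string $X^*$ within Hamming distance $n/\tau$ of the input $X$. A constant number of short protocols then test that $X^*$ is Boolean, that it is in the language, and that it agrees with the verifier's samples. If $X$ is far from the language under the unknown distribution, one of the three statements is false. The remaining linear claims are checked by the folding technique of \cite{RVW13}, which needs few random bits.

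\subsection{Related Work}

\paragraph{Interactive hashing.}
The one-block protocol of Section~\ref{sec:hash} is a variant of that of Naor, Ostrovsky, Venkatesan and Yung \cite{NOVY98}. Its analysis follows their approach and that of Haitner and Reingold \cite{HR14}, and its second stage is information-theoretic interactive hashing in the spirit of \cite{DHRS07}. It was known that exponential hardness brings the round complexity of statistically hiding commitments down to a constant \cite{HRVW09}. Kushilevitz and Ostrovsky \cite{KO00} used interactive hashing to save a vanishing fraction of the communication in private information retrieval. Our contribution is the recursive composition, which turns a constant-factor saving into a polynomial one and supports local openings, together with its analysis. The rewinding step at a single node is the one used to analyse Kilian's protocol \cite{BG08,CDGSY24}.

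\paragraph{Hashing from one-wayness.}
Holmgren and Lombardi \cite{HL18} construct collision-resistant hashing from a stronger assumption, on the hardness of inverting two independent challenges at once. Lemma~\ref{lem:inj} uses a domain restriction of the kind found in their work. The black-box lower bounds of \cite{HHRS15} for statistically hiding commitments are in terms of the input length of the one-way permutation. That length is polylogarithmic here, so there is no conflict.

\paragraph{Other succinct arguments.}
With \emph{quantum} communication, succinct arguments for $\NP$ follow from pseudorandom unitaries \cite{GJMZ23}; see \cite{BM26} for recent developments. Our protocols are classical. Arguments of proximity with very few messages are known from assumptions such as fully homomorphic encryption \cite{KR15}. Proofs and arguments of proximity have lately been applied to the verification of computations that consult an oracle \cite{CKX26,GK26}.

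\section{Preliminaries and definitions}

Logarithms are in base two, and $\tilde O$ hides factors polylogarithmic in the input length $n$. A family of functions is \emph{pairwise independent} if a random member maps any two distinct points to independent uniform values. We use the standard polynomial-time families, whose members are described by uniformly random strings of linear length. For a field $\F$ and $Y\in\F^{2^\ell}$, the multilinear extension of $Y$ is
\[
\widetilde Y(\xi)=\sum_{z\in\bits^\ell}\eq(\xi,z)\,Y_z,\qquad \eq(\xi,z)=\prod_{i}\big(\xi_iz_i+(1-\xi_i)(1-z_i)\big).
\]

\subsection{One-way functions}\label{sec:owf}

We allow keyed families. A \emph{function} $f$ is a polynomial-time computable family $f_s:\bits^\kappa\to\bits^{\poly(\kappa)}$, where the key $s$ is a uniformly random, possibly empty, string of length $\poly(\kappa)$. An inverter gets $s$ and $f_s(x)$ for a uniform $x$, and succeeds if it outputs a preimage.

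\begin{definition}[\textbf{Hardness}]
For $0<\gamma\le1$, the function $f$ is \emph{$\gamma$-hard} if every probabilistic machine with $2^{o(\kappa)}$ bits of advice and running time $t(\kappa)$ inverts it with probability at most $t(\kappa)\cdot2^{-\gamma\kappa+o(\kappa)}$. It is \emph{$S(\kappa)$-secure} if, for large $\kappa$, no circuit of size $S(\kappa)$ inverts it with probability more than $1/S(\kappa)$.
\end{definition}

A $2^{\gamma\kappa}$-secure function is $\gamma$-hard, so the usual notion of exponential security implies ours.

\begin{definition}[\textbf{Regularity}]
The function $f$ is \emph{regular} if there is $d=d(\kappa)\ge0$, not necessarily computable, such that for all but a $2^{-\Omega(\kappa)}$ fraction of keys $s$, every point in the image of $f_s$ has between $2^d/\poly(\kappa)$ and $2^d$ preimages.
\end{definition}

\subsection{Arguments and arguments of proximity}

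An \emph{argument} for a language $L$ is an interactive protocol in which the honest prover always makes the verifier accept inputs in $L$. For every family of polynomial-size provers and all large $n$, each input outside $L$ is accepted with probability at most $1/3$. Sequential repetition reduces this error. Communication is counted in both directions.

For a distribution $\sD$ on the positions, let $d_\sD(X,L)=\min_{Y\in L\cap\bits^n}\Pr_{i\sim\sD}[X_i\ne Y_i]$. The next definition is that of \cite{AGRR23} with computational soundness.

\begin{definition}[\textbf{Distribution-free argument of proximity}]
The verifier gets $n$ and $\eps$. It may query $X\in\bits^n$, and may draw independent samples $(i,X_i)$ with $i\sim\sD$. We require the following for every $\sD$.
\begin{itemize}
\item Completeness: if $X\in L$, the verifier always accepts the honest prover.
\item Soundness: for every family of polynomial-size provers, which may depend on $X$ and $\sD$, and all large $n$, if $d_\sD(X,L)>\eps$ then the verifier accepts with probability at most $1/3$.
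\end{itemize}
\end{definition}

\subsection{Tools from proof systems}

Nondeterministic time is the same on Turing machines and on random-access machines up to polylogarithmic factors \cite{GS89}, so we do not distinguish them. We use four published results.

\begin{theorem}[\textbf{Good codes} \cite{Jus72}]\label{thm:code}
There are a constant $\delta_0>0$ and a map $E$, computable in quasi-linear time, that encodes the strings of each length $\ell$ by strings of length $O(\ell)$ with relative distance at least $\delta_0$. By padding, the output length is a power of two.
\end{theorem}

\begin{theorem}[\textbf{PCPs of proximity} \cite{BGHSV05,Mie09}]\label{thm:pcpp}
Let $\mathcal L$ be a set of pairs $(e,Z)$ decidable in nondeterministic quasi-linear time, and let $\delta>0$ be a constant. There is a non-adaptive verifier that gets $e$ and $|Z|$, queries $Z$ and a proof $\Pi$ of length quasi-linear in $|e|+|Z|$, and runs in time $\poly(|e|,\log|Z|)$, such that:
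\begin{itemize}
\item If $(e,Z)\in\mathcal L$, a proof that is always accepted can be computed in polynomial time from an accepting computation.
\item If $Z$ differs in more than a $\delta$ fraction of positions from every $Z'$ of the same length with $(e,Z')\in\mathcal L$, then every proof is accepted with probability at most $1/10$.
\end{itemize}
\end{theorem}

In the next two theorems, $n$ is a power of two and $\F$ is a field of characteristic two with $n^3\le|\F|\le\poly(n)$. Both protocols are public-coin, and have communication and verifier time $\polylog(n)$.

\begin{theorem}[\textbf{\cite{GKR15}, in the form stated in \cite{AGRR23}}]\label{thm:gkr}
For every $L$ in logspace-uniform $\NC$, there is a protocol whose verifier has no access to the input $X\in\bits^n$, and either rejects or outputs a pair $(\xi,v)\in\F^{\log n}\times\F$. If $X\in L$, a polynomial-time prover makes it always output a pair with $\widetilde X(\xi)=v$. If $X\notin L$, then for every prover this happens with probability at most $1/2$.
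\end{theorem}

\begin{theorem}[\textbf{Sumcheck} \cite{LFKN92}]\label{thm:sumcheck}
There is a protocol whose verifier gets $c\in\F$, and either rejects or outputs a pair $(\xi,c')$, with the following guarantee for every polynomial $g$ in $\log n$ variables of individual degree at most $3$. If $\sum_{z\in\bits^{\log n}}g(z)=c$, the honest prover makes it always output a pair with $g(\xi)=c'$, using $\poly(n)$ time and evaluations of $g$. Otherwise, for every prover this happens with probability at most $3\log n/|\F|$.
\end{theorem}

\section{Compressing by Interactive Hashing}\label{sec:hash}

In this section we bind a sender to $K$ symbols while it sends only $R<K$ symbols. Let $b$ be a security parameter, and put $B=2^b$ and $\Sigma=\bits^b$. The integers $K$ and $R$ are polynomial-time computable from $1^b$, and satisfy $2\le R<K\le b$ for large $b$. They are constants except in the third item of Theorem~\ref{thm:range}.

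\begin{definition}[\textbf{Interactive hash scheme}]\label{def:ih}
A \emph{$(K,R)$-interactive hash scheme} is a polynomial-time algorithm $H$. It takes a hint $D\in\{0,\dots,K\}$, keys $\rho_1,\dots,\rho_j$ of length $\poly(b)$ with $j\le R$, and a block $x\in\Sigma^K$. It outputs a symbol $H_D(\rho_1,\dots,\rho_j;x)\in\Sigma$.

In the \emph{binding game}, for $j=1,\dots,R$ in turn, the adversary receives a uniformly random key $\rho_j$ and answers with $z_j\in\Sigma$. A block $x$ is \emph{consistent} if $H_D(\rho_1,\dots,\rho_j;x)=z_j$ for all $j$. The adversary wins if it then outputs two distinct consistent blocks.

The scheme is \emph{binding} if there is a sequence of \emph{correct hints} $D=D(b)$ for which every family of adversaries of size $2^{o(b)}$ wins with probability $2^{-\Omega(b)}$.
\end{definition}

The hint stands for the unknown regularity of $f$. We will eventually run all hints side by side.

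\subsection{The protocol}

Let $\kappa=Kb$, and identify $\Sigma^K$ with $\bits^\kappa$.

\begin{protocol}[\textbf{Hashing one block}]\label{pcl:hash}
Let $D\le R-5$ and $R_1=R-D-4$. (For larger hints, $H_D$ is constant.) The key $\rho_j$ describes a pairwise independent function $h_j$ with range $\Sigma$. The first key also contains a key $s$ for $f$.
\begin{enumerate}
\item In each of the first $R_1$ rounds, the answer on block $x$ is $h_j(f_s(x))$.
\item In each of the remaining $D+4$ rounds, the answer on block $x$ is $h_j(x)$.
\end{enumerate}
\end{protocol}

The first stage confines an efficient sender to a short list of values $f_s(x)$. The second stage leaves it at most one preimage of this list.

\subsection{Proof of binding}

\begin{lemma}\label{lem:bucket}
Let $h$ be a random member of a pairwise independent family with range $\Sigma$, and let $z(h)\in\Sigma$ be any function of $h$.
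\begin{enumerate}
\item For every set $S$, we have $\E\,|\{y\in S:h(y)=z(h)\}|\le|S|/B+\sqrt{|S|}$.
\item Fewer than $B^2$ points $y$ satisfy $\Pr[h(y)=z(h)]>2/B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $c\in\Sigma$, let $N_c=|S\cap h^{-1}(c)|$. It has mean $|S|/B$ and, by pairwise independence, variance at most $|S|/B$. Hence
\[
\E\big(N_{z(h)}-|S|/B\big)^2\le\sum_c\E\big(N_c-|S|/B\big)^2\le|S|,
\]
and the first item follows from Jensen's inequality. If the set $S$ of points in the second item is non-empty, the first item gives $2|S|/B<|S|/B+\sqrt{|S|}$. That is, $|S|<B^2$.
\end{proof}

\begin{lemma}[\textbf{Binding lemma}]\label{lem:bind}
Let $f$ be regular with parameter $d$, and suppose that $D=\lceil d/b\rceil\le R-5$. For every adversary $A$ of size $S$ against Protocol~\ref{pcl:hash}, there is an inverter for $f$ with advice $(A,D)$ and running time $B\cdot\poly(S,\kappa)$, whose success probability $p$ satisfies
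\[
\Pr[A\text{ wins}]\le2^{-\Omega(\kappa)}+4^RB^{-1/3}+\poly(\kappa)\cdot4^RB^{K-R+5}\cdot p .
\]
\end{lemma}

\begin{proof}
Fix the coins of $A$ and a key $s$ for which the regularity bounds hold. We average over both at the end, and the other keys account for the first term. Now $z_j$ is a function of $h_1,\dots,h_j$.

For $j\le R_1$, given $h_1,\dots,h_{j-1}$, define
\[
a_j(y)=\Pr_{h_j}[h_j(y)=z_j],\qquad Y_j=\{y:a_j(y)>2/B\}.
\]
Let $Y=Y_1\cup\dots\cup Y_{R_1}$. This set is determined by the end of the first stage, and $|Y|\le RB^2$ by Lemma~\ref{lem:bucket}. If $A$ wins, then one of the following events occurs.
\begin{itemize}
\item $\mathsf{Heavy}$: two distinct elements of $f_s^{-1}(Y)$ are consistent.
\item $\mathsf{Light}$: $A$ outputs a consistent block $x$ with $f_s(x)\notin Y$.
\end{itemize}

\paragraph{The heavy case.}
Condition on the first stage. Let $S_i$ be the set of elements of $f_s^{-1}(Y)$ that agree with the first $i$ answers of the second stage, and let $\mu_i=\E|S_i|$. Then $\mu_0\le RB^2\cdot2^d\le RB^{D+2}$. By Lemma~\ref{lem:bucket} and Jensen's inequality,
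\[
\mu_{i+1}\le\mu_i/B+\sqrt{\mu_i}\le2\max(\mu_i/B,\,B).
\]
By induction $\mu_i\le2^i\max(\mu_0/B^i,B)$, and so $\mu_{D+1}\le R2^RB$. By Markov's inequality, $|S_{D+1}|\le B^{4/3}$ except with probability $R2^RB^{-1/3}$.

Three rounds remain. A fixed pair of distinct blocks collides under all three hash functions with probability $B^{-3}$, and $S_{D+1}$ contains at most $B^{8/3}$ pairs. Therefore
\[
\Pr[\mathsf{Heavy}]\le(R2^R+1)B^{-1/3}\le4^RB^{-1/3}.
\]

\paragraph{The light case.}
On input $(s,y)$, the inverter picks coins for $A$ and proceeds as follows. In round $j\le R_1$ it tries up to $B$ independent functions $h_j$, rewinding $A$ each time. It keeps the first one for which $A$ answers $h_j(y)$, and gives up if there is none. It then runs the second stage once, with fresh functions. If one of the blocks output by $A$ is a preimage of $y$, it outputs that block.

Let $G_y$ be the set of sequences $(h_1,\dots,h_R)$ on which $y\notin Y$ and $A$ outputs a consistent preimage of $y$. Fix a sequence in $G_y$ and a round $j\le R_1$. Then $h_j(y)=z_j$ and $a_j(y)\le2/B$. Given that the inverter has kept $h_1,\dots,h_{j-1}$, it keeps $h_j$ with probability
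\[
\Pr[h_j]\cdot\sum_{i=0}^{B-1}(1-a_j(y))^i\ \ge\ \Pr[h_j]\cdot\sum_{i=0}^{B/2-1}\Big(1-\frac{2i}B\Big)\ \ge\ \Pr[h_j]\cdot\frac B4 .
\]
So the inverter succeeds on $y$ with probability at least $(B/4)^{R_1}\Pr[G_y]$, where $\Pr[G_y]$ refers to the real game.

Each $y$ in the image of $f_s$ is the challenge with probability at least $2^{d-\kappa}/\poly(\kappa)$. Also, $\sum_y\Pr[G_y]\ge\Pr[\mathsf{Light}]$. The inverter therefore succeeds with probability at least
\[
\frac{2^{d-\kappa}}{\poly(\kappa)}\,(B/4)^{R_1}\Pr[\mathsf{Light}].
\]
Finally, $2^{\kappa-d}\le B^{K-D+1}$ and $K-D+1-R_1=K-R+5$. Rearranging and averaging gives the last term of the lemma.
\end{proof}

\subsection{Choosing the parameters}

\begin{proposition}\label{prop:ih}
Let $f$ be regular. Protocol~\ref{pcl:hash} is a binding $(K,R)$-interactive hash scheme in each of the following cases.
\begin{enumerate}
\item $f$ is $\gamma$-hard, $K\ge8/\gamma$ is a constant, and $R=\lceil(1-\gamma)K\rceil+7$.
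\item $f$ is $2^{\kappa^c}$-secure for a rational $c\in(1/2,1)$, $K=\lceil(8b)^{1/c}/b\rceil$, and $R=K-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
The correct hint is $D=\lceil d/b\rceil$. In both cases $K=o(b)$, so the factors $4^R$ and $\poly(\kappa)$ are $B^{o(1)}$. For an adversary of size $2^{o(b)}$, the inverter of Lemma~\ref{lem:bind} has $2^{o(b)}$ bits of advice and runs in time $B^{1+o(1)}$. It remains to check that $D\le R-5$ and to bound $B^{K-R+5}p$. For the former, note that guessing a random input inverts $f$ with probability at least $2^{d-\kappa}/\poly(\kappa)$.

In the first case, $R<(1-\gamma)K+8\le K$. The guessing attack shows that $d\le(1-\gamma)\kappa+o(\kappa)$, so $D\le R-6$ for large $b$. Hardness gives $p\le B^{1-\gamma K+o(1)}$, and hence $B^{K-R+5}p\le B^{-1+o(1)}$.

In the second case, $2^{\kappa^c}\ge B^8$. The guessing attack shows that $d\le\kappa-7b$ for large $b$, so again $D\le R-6$. Security gives $p\le B^{-8}$, and hence $B^{K-R+5}p\le B^{-2}$.
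\end{proof}

A function that is hard enough can be made regular by restricting its domain.

\begin{lemma}\label{lem:inj}
If there is a $\gamma$-hard function with $\gamma>2/3$, then there is a regular $(3\gamma-2)$-hard function.
\end{lemma}

\begin{proof}
Let $f$ be $\gamma$-hard. Identify $\bits^{3\kappa}$ with a field, and $\bits^\kappa$ with a subset of it. Choose uniform field elements $a,a'$, replace $a$ by $1$ if it is zero, and let $\phi(x)=ax+a'$. Define $g_{s,\phi}(x)=f_s(\phi(x))$ for $x\in\bits^\kappa$.

By the guessing attack, two independent uniform inputs of length $3\kappa$ collide under $f_s$ with probability at most $2^{-3\gamma\kappa+o(\kappa)}$, on average over $s$. For $x\ne x'$, the pair $(\phi(x),\phi(x'))$ takes each value with probability at most $2\cdot2^{-6\kappa}$. By a union bound over pairs, $g_{s,\phi}$ is injective except with probability $2^{(2-3\gamma)\kappa+o(\kappa)}=2^{-\Omega(\kappa)}$. So $g$ is regular, with $d=0$.

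Suppose that $I$ inverts $g$ in time $t$ with probability $p$. To invert $f$ on $(s,y)$, choose $\phi$, run $I$ on $((s,\phi),y)$, and apply $\phi$ to the result. The hidden preimage lies in the image of the injective map $\phi$ with probability $2^{-2\kappa}$. Conditioned on this event, the input to $I$ has the right distribution. Hence $2^{-2\kappa}p\le t\cdot2^{-3\gamma\kappa+o(\kappa)}$, as required.
\end{proof}

\section{Succinct Commitments with Local Openings}\label{sec:commit}

From now on, fix a binding $(K,R)$-interactive hash scheme, and set
\[
b=\lceil\log n\cdot\log\log n\rceil,\qquad\beta=\frac{\log R}{\log K}.
\]
Then $b$, $K$ and the key length are $\polylog(n)$, and every polynomial-size adversary wins the binding game with probability $n^{-\omega(1)}$. In this section we use the correct hint and omit it from the notation.

\subsection{The commitment scheme}

The sender holds $\pi\in\Sigma^N$, where $N=K^\lambda\le\poly(n)$ and $\lambda\ge1$. Positions are numbered from $0$. \emph{Block $i$} of a string consists of positions $Ki,\dots,Ki+K-1$.

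Consider the complete $R$-ary tree of depth $\lambda$, in which the children of a node $v$ are $v1,\dots,vR$. A node $v$ at depth $\ell$ will carry a string $\pi_v$ of length $K^{\lambda-\ell}$, and the root carries $\pi$. We write $\rho_{v,\le j}$ for $(\rho_{v,1},\dots,\rho_{v,j})$.

\begin{protocol}[\textbf{Recursive commitment}]\label{pcl:commit}
\mbox{}

\emph{Committing.} Run $\Commit$ at the root, where $\Commit(v)$ is defined as follows. If $v$ is a leaf, the sender sends the single symbol $\pi_v$. Otherwise, for $j=1,\dots,R$ in turn:
\begin{enumerate}
\item The receiver sends a fresh uniform key $\rho_{v,j}$.
\item For every $i$, the sender sets $\pi_{vj}[i]=H(\rho_{v,\le j};\text{block $i$ of }\pi_v)$.
\item The parties run $\Commit(vj)$ to completion.
\end{enumerate}

\emph{Opening position $i$.} Let $i_\ell=\lfloor i/K^\ell\rfloor$.
\begin{enumerate}
\item For each $\ell<\lambda$ and each node $v$ at depth $\ell$, the sender sends a block $x_v$, which should be block $i_{\ell+1}$ of $\pi_v$. We say that $x_v$ is \emph{presented for} $(v,i_{\ell+1})$.
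\item For such a node, let $\val_v=x_v[i_\ell\bmod K]$. For a leaf $v$, let $\val_v$ be the symbol sent in $\Commit(v)$.
\item The opening is \emph{valid} if $H(\rho_{v,\le j};x_v)=\val_{vj}$ for every internal node $v$ and every $j$. Its \emph{value} is $\val_v$ for the root $v$.
\end{enumerate}
\end{protocol}

\paragraph{Completeness.}
If the sender is honest, then $\val_v=\pi_v[i_\ell]$ at every node of depth $\ell$. So the opening is valid and has value $\pi[i]$.

\paragraph{Complexity.}
The tree has at most $2R^\lambda=2N^\beta$ nodes. Hence committing, and each opening, take $N^\beta\cdot\polylog(n)$ communication and receiver time. The strings $\pi_v$ have total length at most $(\lambda+1)N$, so the sender runs in time $N\cdot\polylog(n)$.

\subsection{Extraction}

We need the commitment to bind within a larger protocol. An \emph{experiment} is a random transcript with the following properties.
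\begin{itemize}
\item Each message is sampled from the preceding transcript by a circuit of size $\poly(n)$, and the transcript has length $\poly(n)$.
\item It contains a commit phase of Protocol~\ref{pcl:commit}, in which every key is uniform and independent of the preceding transcript. The sender's messages are arbitrary.
\item It ends with a list of purported openings of this commitment.
\end{itemize}
A \emph{continuation} of a partial transcript is a sample of the rest of the experiment, given that partial transcript.

\begin{lemma}[\textbf{Extraction lemma}]\label{lem:extract}
For every experiment and every $\delta\ge1/\poly(n)$, there is a randomised algorithm that maps the transcript at the end of the commit phase to a string $\hat\pi\in\Sigma^N$, with the following property. Except with probability $\delta+n^{-\omega(1)}$, every valid opening of a position $i$ in the final list has value $\hat\pi[i]$.
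\end{lemma}

\begin{proof}
Let $M=\lceil\lambda N/\delta\rceil$, and let $T_v$ be the transcript at the moment when $\Commit(v)$ ends. We define a string $\hat\pi_v$ for each node, children before parents, and output the string at the root.

For a leaf, $\hat\pi_v$ is the symbol that was sent. For an internal node $v$, call a block $x$ \emph{admissible for $(v,i)$} if
\[
H(\rho_{v,\le j};x)=\hat\pi_{vj}[i]\qquad\text{for all }j=1,\dots,R.
\]
Sample $M$ independent continuations of $T_v$. Set block $i$ of $\hat\pi_v$ to be the first admissible block that is presented for $(v,i)$ in these continuations, or to zero if there is none.

Two features of this definition are important. First, $\hat\pi_v$ depends only on $T_v$ and the extractor's coins. Second, the continuations are runs of the original experiment and involve no extraction. So all the strings $\hat\pi_v$ are computed by a circuit of size $\poly(n)$.

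Let $E_{v,i}$ be the event that the actual transcript presents, for $(v,i)$, an admissible block that differs from block $i$ of $\hat\pi_v$.

\paragraph{If no $E_{v,i}$ occurs, extraction succeeds.}
Take a valid opening of a position $i$. We show by induction from the leaves that $\val_v=\hat\pi_v[i_\ell]$ at every node $v$ of depth $\ell$. For leaves this holds by definition. For an internal node, validity and the induction hypothesis give
\[
H(\rho_{v,\le j};x_v)=\val_{vj}=\hat\pi_{vj}[i_{\ell+1}]\qquad\text{for all }j.
\]
So $x_v$ is admissible for $(v,i_{\ell+1})$, and must equal block $i_{\ell+1}$ of $\hat\pi_v$. Reading its entry number $i_\ell\bmod K$ completes the induction.

\paragraph{Each $E_{v,i}$ is unlikely.}
Condition on $T_v$ and on the strings extracted at the proper descendants of $v$. This fixes which blocks are admissible. The actual continuation of $T_v$ and the $M$ sampled ones are now independent and identically distributed. If $E_{v,i}$ occurs, then one of the following holds.
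\begin{enumerate}
\item[(a)] The actual continuation presents an admissible block for $(v,i)$, and none of the sampled ones does.
\item[(b)] The $M+1$ continuations together present two distinct admissible blocks for $(v,i)$.
\end{enumerate}
If $q$ is the probability that one continuation presents an admissible block, then (a) has probability $q(1-q)^M\le1/M$.

We bound the unconditional probability of (b) with an adversary for the binding game. It simulates the experiment until $\Commit(v)$ begins. On receiving its $j$th key, it does the following.
\begin{enumerate}
\item It uses that key as $\rho_{v,j}$, and simulates the experiment until $\Commit(vj)$ ends.
\item It runs the extractor on the subtree of $vj$, and answers $z_j=\hat\pi_{vj}[i]$.
\end{enumerate}
This is possible before the next key arrives, because $\hat\pi_{vj}$ depends only on $T_{vj}$. The continuations used to compute it are sampled by the adversary itself, with keys of its own.

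After round $R$, the adversary samples $M+1$ continuations of $T_v$, and outputs two distinct admissible blocks if they present any. The simulation is perfect, and the admissible blocks are exactly the consistent blocks of Definition~\ref{def:ih}. So this polynomial-size adversary wins whenever (b) occurs. Applying binding to the worst pair $(v,i)$ gives
\[
\Pr[E_{v,i}]\le1/M+n^{-\omega(1)}\qquad\text{for all }(v,i).
\]
At depth $\ell$ there are $R^\ell K^{\lambda-\ell-1}\le N$ pairs $(v,i)$. A union bound over the $\lambda$ depths proves the lemma.
\end{proof}

\section{Succinct Arguments for $\NP$}

\subsection{Compressing long messages}

All of our arguments come from one compiler. It applies to statistically sound protocols in which the prover's long messages are examined only at the end.

\begin{definition}[\textbf{Long-message protocol}]
A protocol is a \emph{long-message protocol} with parameters $(r,N)$ if the following hold.
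\begin{enumerate}
\item The verifier's messages consist of fresh coins and fresh samples. It uses no other randomness.
\item The prover's messages include $r\ge1$ \emph{long} messages $\alpha_1,\dots,\alpha_r$ of predetermined lengths, which the verifier does not read. All other messages, in both directions, are \emph{short}.
\item At the end, the verifier uses the short messages and its access to the input either to reject or to compute a string $u$. In the latter case, the protocol accepts if and only if a fixed nondeterministic machine $\Phi$ accepts $(u,\alpha_1,\dots,\alpha_r)$. The input length and running time of $\Phi$ are at most $N$.
\end{enumerate}
The verifier's running time does not include that of $\Phi$.
\end{definition}

\begin{theorem}[\textbf{The compiler}]\label{thm:compile}
Consider a long-message protocol with parameters $(r,N)$, short messages of total length $c_0$ and verifier time $t_0$, all at most $\poly(n)$. Suppose that it has perfect completeness, and soundness error $1/10$ against unbounded provers.

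Then there is an argument for the same problem with the same queries and samples. Its communication is $c_0+N^\beta\poly(r,\log n)$, and its verifier time is $\tilde O(t_0)+N^\beta\poly(r,\log n)$. Given an accepting computation of $\Phi$, the prover does $\poly(n)$ additional work. The verifier's additional messages are public coins.
\end{theorem}

\begin{proof}
Let $N'=O(N)$ be a power of two that is at least $N$ and at least the length of $E(\alpha)$ for all $|\alpha|\le N$. Let $\bar E(\alpha)$ be $E(\alpha)$ repeated to length $N'$. On strings of a given length, $\bar E$ has relative distance at least $\delta_0$.

For strings $C_0,\dots,C_r$ of length $N'$, let $\langle C_0,\dots,C_r\rangle$ be the concatenation of the encoded columns $E(C_0[i],\dots,C_r[i])$ over all positions $i$. Each of its bits is determined by one bit of each $C_j$. Let $\mathcal L$ consist of the pairs $(e,Z)$ such that $e$ lists $N'$ and the lengths of some strings $u,\alpha_1,\dots,\alpha_r$ that $\Phi$ accepts within $N'$ steps, and
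\[
Z=\langle\bar E(u),\bar E(\alpha_1),\dots,\bar E(\alpha_r)\rangle .
\]
The set $\mathcal L$ is decidable in nondeterministic quasi-linear time. Apply Theorem~\ref{thm:pcpp} to it with $\delta=\delta_0^2/3$.

To \emph{commit} to a bit string, the prover stores each bit as the first bit of a symbol, and pads the length to a power of $K$. It then runs Protocol~\ref{pcl:commit} once for each of the $K+1$ hints. An opening consists of an opening in every copy, and is valid if all of them are valid and have the same value.

\begin{protocol}[\textbf{The compiled argument}]\label{pcl:compile}
\mbox{}
\begin{enumerate}
\item Run the long-message protocol. In place of sending $\alpha_j$, the prover commits to $C_j=\bar E(\alpha_j)$.
\item The verifier rejects if the original verifier does. Otherwise both parties compute $u$, and set $C_0=\bar E(u)$.
\item The prover commits to a PCP of proximity $\Pi$ for $Z=\langle C_0,\dots,C_r\rangle$.
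\item The verifier sends coins for the verifier of Theorem~\ref{thm:pcpp}. The prover opens the positions of $C_1,\dots,C_r$ and $\Pi$ that are needed to answer its queries.
\item The verifier accepts if all openings are valid and the verifier of Theorem~\ref{thm:pcpp} accepts.
\end{enumerate}
\end{protocol}

\paragraph{Completeness and complexity.}
Completeness is inherited from the components. There are $r+1$ commitments, to strings of length at most $N\poly(r,\log n)$, and $\poly(r,\log n)$ openings. The string $u$ is not sent. The verifier computes $E(u)$ in time $\tilde O(t_0)$, and never writes out $C_0$. The stated bounds follow.

\paragraph{Soundness.}
Fix an instance that should be rejected and a polynomial-size prover $P^*$. By non-uniformity we may take $P^*$ to be deterministic. If the verifier draws samples, replace $\sD$ by a distribution with dyadic probabilities of $O(n)$ bits, at statistical distance at most $2^{-n}$ from it. This changes every acceptance probability by $o(1)$.

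With the input and this distribution hard-wired, the interaction is an experiment in the sense of Lemma~\ref{lem:extract}, since the verifier has no hidden state. For each commitment, apply the lemma to the copy with the correct hint, with error $1/(n(r+1))$. This gives bit strings $\hat C_1,\dots,\hat C_r$ and $\hat\Pi$, each defined as soon as its commit phase ends. Except with probability $o(1)$, all valid openings agree with them.

Let $\hat\alpha_j$ be a string of the prescribed length whose encoding under $\bar E$ is nearest to $\hat C_j$. Consider the following unbounded prover for the original protocol. It runs $P^*$, generates the commitment keys itself, relays the short messages, and sends $\hat\alpha_j$ as its $j$th long message. The original verifier does not read long messages, so this simulates Step 1 perfectly. By soundness of the original protocol, the probability that Step 2 does not reject and $\Phi$ accepts $(u,\hat\alpha_1,\dots,\hat\alpha_r)$ is at most $1/10+o(1)$.

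Suppose instead that $\Phi$ does not accept this tuple. We claim that $\hat Z=\langle C_0,\hat C_1,\dots,\hat C_r\rangle$ is more than $\delta$-far from every $Z'$ with $(e,Z')\in\mathcal L$. Otherwise, let $Z'$ encode the accepted tuple $(u',\alpha'_1,\dots,\alpha'_r)$. Distinct columns have encodings at relative distance at least $\delta_0$, so $\hat Z$ and $Z'$ differ in at most a $\delta_0/3$ fraction of their columns. Then $\hat C_j$ is within relative distance $\delta_0/3$ of $\bar E(\alpha'_j)$, which forces $\hat\alpha_j=\alpha'_j$. In the same way $u=u'$, a contradiction.

The coins of Step 4 are independent of $\hat Z$ and $\hat\Pi$. So in this case they lead to acceptance of $(\hat Z,\hat\Pi)$ with probability at most $1/10$. In total, $P^*$ succeeds with probability at most $1/5+o(1)<1/3$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:np} and~\ref{thm:range}}

\paragraph{The value of $\beta$.}
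Suppose that there is a regular $\gamma$-hard function. Apply the first item of Proposition~\ref{prop:ih} with $K=\lceil16/\gamma\rceil$. Then $R\le(1-\gamma/2)K$, and so $\beta\le1-\gamma/(2\ln K)$.

Suppose that there is an arbitrary $\gamma$-hard function with $\gamma>2/3$. Lemma~\ref{lem:inj} gives a regular $\gamma'$-hard function with $\gamma'=3\gamma-2>0$, so the previous paragraph applies. If $0.9\le\gamma'<1$, we may instead take $K=\lfloor1/(1-\gamma')\rfloor$. Then $R\le8$, and $\beta\le3/\log K=O(1/\log\frac1{1-\gamma})$. If $\gamma=1$, then $R=7$ for every constant $K\ge8$, so $\beta$ is as small as we wish.

Finally, suppose that there is a regular $2^{\kappa^c}$-secure function. The second item of Proposition~\ref{prop:ih} gives $K=(\log n)^{1/c-1+o(1)}$ and $1-\beta\ge1/(K\ln K)$.

\paragraph{Languages in $\NTIME(T)$.}
On input $x$, the prover sends its nondeterministic choices as one long message. The verifier sets $u=x$, and $\Phi$ runs the machine for the language with those choices. This protocol has $r=1$ and $N=\tilde O(T)$, so Theorem~\ref{thm:compile} gives the first item of Theorem~\ref{thm:np}.

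\paragraph{Relations in $\NC$.}
The prover sends the witness $w\in\bits^m$ as one long message. Pad $x$ and $w$ with zeros to a common length that is a power of two. The parties run the protocol of Theorem~\ref{thm:gkr} on the concatenation $(x,w)$ four times in sequence, with short messages. Each run that does not reject ends with a claim
\[
(1-\xi_0)\,\widetilde x(\xi)+\xi_0\,\widetilde w(\xi)=v .
\]
The verifier computes the values $\widetilde x(\xi)$ in time $\tilde O(n)$, and puts them in $u$ together with the claims. The machine $\Phi$ computes the values $\widetilde w(\xi)$ in time $m\cdot\polylog(n)$ and checks the claims.

If $x$ has no witness, then whichever $w$ was sent, all four claims are true with probability at most $1/16$. Theorem~\ref{thm:compile}, with $r=1$ and $N=m\cdot\polylog(n)$, gives the second item of Theorem~\ref{thm:np}. Together with the values of $\beta$ above, this proves both theorems.\qed

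\section{Distribution-Free Arguments of Proximity}

The main work in this section is a long-message protocol for $\NC$ with $N=n^{1+o(1)}/\tau$. By padding, we assume that $n$ is a power of two. Let $\F$ be a field as in Theorem~\ref{thm:gkr}, and set
\[
t=\lceil n/\tau\rceil,\qquad k=2^{\lceil\sqrt{\log n}\rceil},\qquad J=\lfloor\log_k\tau\rfloor,\qquad n_j=n/k^j,\qquad h=1+\log k .
\]
Then $k^J\le\tau$ and $n_J\le kn/\tau$. Since $J\le\sqrt{\log n}$, both $k$ and $(4h)^J$ are $n^{o(1)}$.

\subsection{The folding protocol}

The protocol and analysis in this subsection adapt those of \cite{RVW13}.

Fix $\omega\in\F$ and a constant number of points $\xi\in\F^{\log n}$. For $0\le j\le J$ and $Y\in\F^{n_j}$, let $\Lambda_j(Y)$ be the vector that lists
\begin{itemize}
\item the \emph{checksum} $\big(\sum_{i<n_j}Y_i\,\omega^{\ell i}\big)_{0\le\ell<2t}$, and
\item for each of the points $\xi$, the value of $\widetilde Y$ at the last $\log n_j$ coordinates of $\xi$.
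\end{itemize}
Here the first coordinates correspond to the most significant bits of an index.

For $j<J$, cut $Y$ into $k$ consecutive \emph{rows} $Y^{(0)},\dots,Y^{(k-1)}$. The maps $\Lambda_j$ are linear, and
\begin{equation}\label{eq:rows}
\Lambda_j(Y)=\sum_{a<k}G_{j,a}\,\Lambda_{j+1}(Y^{(a)})
\end{equation}
for diagonal matrices $G_{j,a}$. Their entries are $\omega^{\ell an_{j+1}}$ in the checksum coordinates. In the other coordinates they are $\eq(\xi',a)$, where $\xi'$ consists of the $\log k$ coordinates of $\xi$ that are dropped at this level.

Let $\Delta_j(Y,\sigma)$ be the least Hamming weight of a vector $e$ with $\Lambda_j(Y+e)=\sigma$, or $\infty$ if there is none.

\begin{protocol}[\textbf{Folding}]\label{pcl:fold}
The claim is that $\Lambda_0(X)=\sigma_0$. Let $Y_0=X$.
\begin{enumerate}
\item For $j=0,\dots,J-1$:
\begin{enumerate}
\item The prover sends, as a long message, vectors $\sigma_{j,a}$ that should equal $\Lambda_{j+1}(Y_j^{(a)})$ for $a<k$.
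\item The verifier picks $w_j$ uniformly from $\{1,2,4,\dots,k\}$, and picks $w_j$ rows independently at random. It sends a vector $z\in\F^k$ that is uniform on the picked rows and zero elsewhere.
\item Define $Y_{j+1}=\sum_az_aY_j^{(a)}$ and $\sigma_{j+1}=\sum_az_a\sigma_{j,a}$.
\end{enumerate}
\item The prover sends, as a long message, a vector $Y'$ that should equal $Y_J$.
\item Let $W=\prod_jw_j$ and $P=\lceil(4h)^J\tau/W\rceil$. The verifier sends a seed of $O(\log n)$ bits that determines $P$ pairwise independent uniform positions of $Y_J$. It computes $Y_J$ at these positions, using at most $W$ queries to $X$ for each.
\item The checks are that $\sigma_j=\sum_aG_{j,a}\sigma_{j,a}$ for all $j<J$, that $\Lambda_J(Y')=\sigma_J$, and that $Y'$ agrees with $Y_J$ at the $P$ positions.
\end{enumerate}
\end{protocol}

Since $W\le k^J\le\tau$, the number of queries is at most $PW\le(4h)^J\tau+\tau=\tau n^{o(1)}$.

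\begin{lemma}\label{lem:fold}
If $\Lambda_0(X)=\sigma_0$, the honest prover passes all checks. If $\Delta_0(X,\sigma_0)>t$, then for every prover some check fails with probability at least $\frac12(2h)^{-J}$.
\end{lemma}

\begin{proof}
Completeness follows from linearity and \eqref{eq:rows}. For soundness, define $\theta_0=n/\tau$ and $\theta_{j+1}=\theta_jw_j/(4kh)$. Suppose that $\Delta_j(Y_j,\sigma_j)\ge\theta_j$, and that the prover's message at level $j$ passes its check. We show that $\Delta_{j+1}(Y_{j+1},\sigma_{j+1})\ge\theta_{j+1}$ with probability at least $1/(2h)$.

Let $\Delta^{(a)}=\Delta_{j+1}(Y_j^{(a)},\sigma_{j,a})$. By \eqref{eq:rows}, corrections for the rows concatenate to a correction for $Y_j$. So $\sum_a\Delta^{(a)}\ge\theta_j$. Since $\sum_{i\le k}1/i\le h$, there is an $i\le k$ such that at least $i$ rows have $\Delta^{(a)}\ge\theta_j/(ih)$.

With probability $1/h$, the number $w_j$ is the power of two in $[k/i,2k/i)$. Given this, one of those $i$ rows, say $a^*$, is picked with probability at least $1-1/e$. It satisfies $\Delta^{(a^*)}\ge\theta_j/(ih)\ge2\theta_{j+1}$.

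Fix all coefficients other than $z_{a^*}$. Suppose that two values $z\ne z'$ of $z_{a^*}$ both give folded claims that are corrected by vectors $e_1$ and $e_2$, respectively, of weight less than $\theta_{j+1}$. Subtracting the two equations shows that $(e_1-e_2)/(z-z')$ corrects row $a^*$. Its weight is less than $2\theta_{j+1}$, a contradiction. So at most one value of $z_{a^*}$ is bad, and the step succeeds with probability at least $\frac1h(1-1/e)(1-1/|\F|)\ge1/(2h)$.

Hence, with probability at least $(2h)^{-J}$, either a check has already failed or $\Delta_J(Y_J,\sigma_J)\ge\theta_J$. In the latter case, any $Y'$ with $\Lambda_J(Y')=\sigma_J$ differs from $Y_J$ on a fraction of positions that is at least
\[
\frac{\theta_J}{n_J}=\frac{W}{(4h)^J\tau}\ge\frac1P .
\]
The number of sampled positions at which they differ then has mean $\mu\ge1$. By pairwise independence, its second moment is at most $\mu+\mu^2$. So it is non-zero with probability at least $\mu/(1+\mu)\ge1/2$.
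\end{proof}

\subsection{Proof of Theorem~\ref{thm:df}}

We begin with the first item. Let $L$ be in logspace-uniform $\NC$. The protocol below singles out one candidate string by a checksum, as in \cite{RRR21}, and compares that candidate with the samples, as in \cite{AGRR23}.

\begin{protocol}[\textbf{A distribution-free long-message protocol for $L$}]\label{pcl:df}
\mbox{}
\begin{enumerate}
\item The verifier sends a uniform $\omega\in\F$. The prover sends the checksum of $X$ as a long message.
\item \emph{Booleanity.} The verifier sends a uniform $\zeta\in\F^{\log n}$. The parties run the sumcheck protocol for
\[
\sum_z\eq(\zeta,z)\,\widetilde X(z)\big(\widetilde X(z)-1\big)=0 .
\]
\item \emph{Membership.} The parties run the protocol of Theorem~\ref{thm:gkr} seven times in sequence.
\item \emph{Agreement.} The verifier draws and sends $\lceil5/\eps\rceil$ samples $(i_\ell,X_{i_\ell})$, together with uniform coefficients $c_\ell\in\F$. Let $g\in\F^n$ be given by $g_z=\sum_{\ell:i_\ell=z}c_\ell$. The parties run the sumcheck protocol for
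\[
\sum_z\widetilde g(z)\,\widetilde X(z)=\sum_\ell c_\ell X_{i_\ell}.
\]
\item Each of the two sumchecks ends with a claimed value of its summand at a point $\xi$. The prover sends a value $v$ for $\widetilde X(\xi)$, and the verifier rejects unless substituting $v$ gives the claimed value.
\item There are now nine claims of the form $\widetilde X(\xi)=v$. Together with the checksum they form a claim $\Lambda_0(X)=\sigma_0$. The parties run Protocol~\ref{pcl:fold} on this claim $\lceil10(2h)^J\rceil$ times in sequence.
\end{enumerate}
The verifier itself performs the checks of Steps 2--5. The string $u$ holds the parameters, $\omega$, the nine claims, the verifier's messages in Step 6, and the entries of the vectors $Y_J$ that it computed. The machine $\Phi$ performs the checks of Protocol~\ref{pcl:fold}.
\end{protocol}

\paragraph{Completeness.}
If $X\in L$ and the prover is honest, every claim is true and every check passes.

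\paragraph{Soundness.}
Suppose that $d_\sD(X,L)>\eps$. Except with probability $n^2/|\F|\le1/n$, the elements $1,\omega,\dots,\omega^{n-1}$ are distinct. In that case, by the Vandermonde determinant, no non-zero vector of weight at most $2t$ has zero checksum. So at most one $X^*\in\F^n$ within Hamming distance $t$ of $X$ has the checksum sent in Step 1.

If there is no such vector, then $\Delta_0(X,\sigma_0)>t$. Otherwise $X^*$ is fixed by the end of Step 1, and one of three cases holds.
\begin{itemize}
\item \emph{$X^*$ is not Boolean.} The sum in Step 2, with $X^*$ in place of $X$, is a non-zero multilinear polynomial in $\zeta$. It vanishes with probability at most $\log n/|\F|$.
\item \emph{$X^*$ is Boolean and not in $L$.} The seven runs of Step 3 all end with claims that are true of $X^*$ with probability at most $2^{-7}$.
\item \emph{$X^*\in L$.} Then $X^*$ and $X$ differ on a set of mass more than $\eps$ under $\sD$. Except with probability $e^{-5}+1/|\F|$, some sample falls in this set and $\sum_\ell c_\ell X^*_{i_\ell}\ne\sum_\ell c_\ell X_{i_\ell}$.
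\end{itemize}
In the first and third cases, apply Theorem~\ref{thm:sumcheck} to the polynomial defined by $X^*$. In every case we find that, except with probability $1/100$ for large $n$, the verifier rejects or one of the nine claims is false of $X^*$. As $X^*$ is the only candidate, a false claim implies $\Delta_0(X,\sigma_0)>t$.

When $\Delta_0(X,\sigma_0)>t$, Lemma~\ref{lem:fold} shows that all repetitions in Step 6 pass with probability at most $e^{-5}$. The total error is below $1/10$.

\paragraph{Complexity.}
The verifier makes $\tau n^{o(1)}$ queries and draws $O(1/\eps)$ samples. The short messages have total length $n^{o(1)}+\tilde O(1/\eps)$. The vector $g$ has $O(1/\eps)$ non-zero entries, so $\widetilde g(\xi)$ can be computed in time $\tilde O(1/\eps)$. Hence the verifier runs in time $\tau n^{o(1)}+\tilde O(1/\eps)$.

There are $r=n^{o(1)}$ long messages, each consisting of $O(kt+n_J)$ field elements. The machine $\Phi$ runs in time quasi-linear in its input length, using fast multipoint evaluation for the checksums of the vectors $Y'$. Since $\tau\le\sqrt n$, we get $N=(n/\tau+\tau)\,n^{o(1)}=n^{1+o(1)}/\tau$. Theorem~\ref{thm:compile} now gives the first item.

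\paragraph{Languages in $\NTIME(T)$.}
For the second item, the prover sends a string $X'$, which should equal $X$, as one long message. The verifier then draws and sends $\lceil3/\eps\rceil$ samples, and lets $u$ be their list. The machine $\Phi$ checks that $X'\in L$ and that $X'$ agrees with the samples.

Completeness is immediate. If $d_\sD(X,L)>\eps$, then any $X'\in L$ agrees with all the samples with probability at most $e^{-3}<1/10$. Here $r=1$ and $N=\tilde O(T+1/\eps)$, and $(T+1/\eps)^\beta\le T^\beta+1/\eps$. Theorem~\ref{thm:compile} completes the proof.\qed

\end{document}
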